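\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,times}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\G}{\Gamma}
\renewcommand{\L}{\Lambda}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\pf}{\textbf{Proof}\quad}

\begin{document}

\title{\textbf{Szemer\'edi's Theorem for sparse corners in every dimension, via sated extensions}}
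\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parskip 7pt
\parindent 0pt

\begin{abstract}
We show that the dilation factor in the multidimensional Szemer\'edi Theorem may be taken from certain sparse sequences:
\begin{thm*}
Let $a(n)$ be a non-constant intersective polynomial, or $\lfloor n^c\rfloor$ for some non-integer $c>1$. For any finite $F\subset\Z^\ell$, any subset of $\Z^\ell$ of positive upper Banach density contains a translate of $a(n)F$ for infinitely many $n$.
\end{thm*}
The polynomial case settles a conjecture of Bergelson, Leibman and Lesigne for all dilation patterns. We also identify the limits of the associated ergodic averages for any number of commuting transformations, which Frantzikinakis and Kuca had done for two. Following Austin, we enlarge the system until the relevant functions are built from partially insensitive ones. The main step shows that every other obstruction can be exchanged for obstructions attached to subgroups of larger rank.
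\end{abstract}

\tableofcontents

\section{Introduction}

A polynomial $p\in\Z[n]$ is \textbf{intersective} if it has a root modulo every positive integer. It need not have an integer root, as $(n^3-19)(n^2+n+1)$ shows. Our main combinatorial result is the following.

\begin{thm}[Sparse multidimensional Szemer\'edi Theorem]\label{thm:comb}
Let $a(n)$ be a non-constant intersective polynomial, or $\lfloor n^c\rfloor$ with $c>1$ not an integer. If $E\subseteq\Z^\ell$ has positive upper Banach density and $F\subset\Z^\ell$ is finite, then the set of $n$ for which $E$ contains a translate of $a(n)F$ has positive lower density.
\end{thm}

When $|F|\ge2$, sublattices of $\Z^\ell$ show that intersectivity is necessary for a polynomial. The case $a(n)=n$ is due to Furstenberg and Katznelson~\cite{FurKat}, and that of polynomials with an integer root to Bergelson and Leibman~\cite{BL}. For $\ell=1$, Bergelson, Leibman and Lesigne~\cite{BLL} treated all jointly intersective families of polynomials, and they conjectured the same in higher dimensions. For fractional powers with $\ell=1$, see~\cite{FW,Fra10}. The corresponding questions for commuting transformations appear in Frantzikinakis' problem list~\cite{Fra16}.

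The closest earlier work is that of Frantzikinakis and Kuca~\cite{FK}, who settled these questions for two commuting transformations, and hence for $|F|\le3$. Frantzikinakis and Sclosa~\cite{FS} have recently proved the conjecture of~\cite{BLL} for pairwise independent polynomials. Our case, in which all the polynomials coincide, is the opposite extreme. The conjecture for arbitrary families is not settled here.

We deduce Theorem~\ref{thm:comb} from a description of ergodic averages which, to our knowledge, is new for every $k\ge3$. Given commuting invertible probability-preserving transformations $T_1,\dots,T_k$ and bounded functions $f_1,\dots,f_k$, write
\[A_N(a):=\frac1N\sum_{n=1}^N\prod_{i=1}^kf_i\circ T_i^{a(n)}.\]

\begin{thm}[Limits of sparse averages]\label{thm:limit}
\begin{itemize}
\item[(i)] If $c>1$ is not an integer, then $\|A_N(\lfloor n^c\rfloor)-A_N(n)\|_2\to0$.
\item[(ii)] For every $\eps>0$ there is $W\ge1$ such that $\limsup_N\|A_N(p)-A_N(q)\|_2\le\eps$ whenever $p,q\in\Z[n]$ are non-constant and all their values lie in one common residue class modulo $W$.
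\end{itemize}
\end{thm}

Since $A_N(n)$ converges by Tao's theorem~\cite{Tao}, part (i) also proves convergence along $\lfloor n^c\rfloor$.

The method comes from Austin's proof of the Density Hales-Jewett Theorem~\cite{Aus11} and its companion~\cite{Aus10}. One enlarges the system until the relevant part of each function is assembled from `insensitive' functions. These agree at two points of the pattern, and so may be moved from one to the other. A maximal, or `sated', enlargement achieves this for all functions at once, and an infinitary removal lemma then gives recurrence.

Austin builds his enlargements from a stationarity of the pattern, which sparse sequences lack. We build them from cube spaces instead, at the price of extra factors that are structured along various subgroups. The new point is that any one of these subgroups can be exchanged for subgroups of larger rank, while the insensitive factors are carried along unchanged. After finitely many exchanges only the insensitive factors remain. No inverse theorem for general box seminorms is needed.

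Several other ideas are borrowed. Improving a seminorm estimate by working with a dual function is the degree lowering of Peluse and Prendiville~\cite{PP}, and exchanging one direction for others is in the spirit of the seminorm smoothing of Frantzikinakis and Kuca~\cite{FK}. Lemma~\ref{lem:concat} is a form of Tao and Ziegler's concatenation theorem~\cite{TZ}. Lemma~\ref{lem:split} builds on Host's magic extensions~\cite{Hos} and is related to a theorem of Leng~\cite{Len}. Lemma~\ref{lem:PET} is a variant of Bergelson's PET induction~\cite{Ber}, and the change of step size in Lemma~\ref{lem:tau} comes from~\cite{Fra10}.

\section{Some background from ergodic theory}

A \textbf{$\G$-system} is a measure-preserving action $T$ of a finitely generated abelian group $\G$ on a standard probability space $(X,\mu)$. Functions are real and bounded. We identify factors with invariant $\s$-algebras, write $f\in\Phi$ when $f$ is $\Phi$-measurable, and do not distinguish a function from its lift to an extension. The factor of $H$-invariant sets is $I(H)$. The symbol $\Av$ denotes an average, or a limit of Ces\`aro averages if the range is infinite.

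Bold letters denote finite lists of subgroups. In a list, an element stands for the group it generates, and $G^{[s]}$ stands for $s$ copies of $G$.

For $\bH=(H_1,\dots,H_s)$ the \textbf{cube system} $X_\bH$ is defined recursively: $X_\emptyset=X$, and $X_{\bH,K}$ is the relatively independent square of $X_\bH$ over $I(K)$. The action is diagonal unless we say otherwise. Its points are tuples $(x_\omega)_{\omega\in\{0,1\}^s}$. We set
\[f^\bH:=\prod_\omega f(x_\omega),\qquad \|f\|_\bH:=\Big|\int f^\bH\Big|^{1/2^s},\qquad \Delta_hf:=\prod_\omega T^{\omega\cdot h}f.\]
The following facts are standard; see~\cite{HK,Hos,TZ}.
\begin{itemize}
\item[(B1)] We have $\int f^\bH=\Av_{h_s\in H_s}\cdots\Av_{h_1\in H_1}\int\Delta_hf$. If all $H_i$ are the same cyclic group, one may also average over any boxes whose sides tend to infinity. The quantity $\|f\|_\bH$ is a seminorm and is independent of the order of $\bH$. It does not decrease when a group is appended or is replaced by a subgroup. Also $\|f^\bH\|_\bK=\|f\|_{\bH,\bK}^{2^s}$.
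\item[(B2)] For each $i$, letting $H_i$ act only on the coordinates with $\omega_i=0$, or only on those with $\omega_i=1$, preserves the measure of $X_\bH$.
\item[(B3)] There is a factor $Z(\bH)$ such that $\|f\|_\bH=0$ if and only if $\sfE(f\,|\,Z(\bH))=0$. Its $L^2$ space is the closed span of the \textbf{dual functions} $w=\Av_h\prod_{\omega\ne0}T^{\omega\cdot h}f_\omega$ with $|f_\omega|\le1$, and these satisfy $|\int wU|\le\|U\|_\bH$. For a single group, $Z(K)=I(K)$.
\item[(B4)] If $v_0=0$, $v_1,\dots,v_k\in\G$ and $|f_i|\le1$, then
\[\limsup_M\Big\|\Av_{m\le M}\prod_{i=1}^kT^{mv_i}f_i\Big\|_2\le\|f_k\|_{v_0-v_k,\dots,v_{k-1}-v_k}.\]
\end{itemize}

\begin{lem}\label{lem:commute}
Conditional expectation onto $Z(\bH)$ commutes with conditional expectation onto any factor $\Phi$. For $f\in\Phi$ it gives the same result whether computed in $\Phi$ or in $X$.
\end{lem}

\pf Let $f\in\Phi$, and let $f'$ be the result computed in $\Phi$. Then $\|f-f'\|_\bH=0$, which by (B1) does not depend on the ambient system. Dual functions of $\Phi$ are dual functions of $X$, so $f'\in Z(\bH)$. Hence $f'=\sfE(f\,|\,Z(\bH))$. This orthogonal projection therefore preserves $L^2(\Phi)$, and so commutes with the projection onto it. \qed

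In particular, the property $f\in Z(\bH)$ persists in extensions, and it implies $f^\bK\in Z(\bH)$.

\begin{lem}\label{lem:concat}
Suppose that $\|f\|_{\bL,K}>0$.
\begin{itemize}
\item[(i)] If $f\in Z(H_1,\dots,H_s)$, then $\|f\|_{\bL,H_1+K,\dots,H_s+K}>0$.
\item[(ii)] If $K$ has finite index in $K'$, then $\|f\|_{\bL,K',K'}>0$.
\end{itemize}
\end{lem}

\pf The function $F:=\sfE(f^\bL\,|\,I(K))$ is non-zero. By Lemma~\ref{lem:commute}, any seminorm $\|\cdot\|_\bK$ that is positive on $F$ is positive on $f^\bL$.

In case (i) the same lemma gives $F\in Z(\bH)$, so $\|F\|_\bH>0$. On $I(K)$ the group $H_i+K$ acts as $H_i$ does, so $\|F\|_{H_1+K,\dots,H_s+K}>0$. In case (ii),
\[\|F\|_{K',K'}^4=\Av_{h\in K'}\|\sfE(F\cdot T^hF\,|\,I(K'))\|_2^2\ge[K':K]^{-1}\|F\|_2^4>0.\]
\qed

A subgroup of $\Z^k$ is \textbf{primitive} if it is a direct summand. By (ii), any member of a list may be replaced by two primitive groups of the same rank without losing positivity.

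\section{Some background on nilsequences}

From now on $a(n)=\lfloor\alpha(n)\rfloor$, where $\alpha$ is either a non-constant member of $\Z[n]$ or $n^c$ with $c>1$ not an integer. A \textbf{modulus} is any positive integer in the first case, and is the integer $1$ in the second.

\begin{lem}\label{lem:tau}
There are a strictly increasing $\tau:\mathbb N\to\mathbb N$ with $\tau(n)/n\to1$, a polynomial $p\in\Z[h]$ of degree $d\ge1$, and real polynomials $R_n$ of degree less than $d$, such that for each fixed $h\in\Z$
\[\alpha(\tau^hn)-p(h)-R_n(h)\to0\quad\hbox{in density as }n\to\infty.\]
\end{lem}

\pf If $\alpha$ is a polynomial, take $\tau(n)=n+1$ and $p=\alpha$. Otherwise put
\[d=\lceil c\rceil,\qquad\theta=1-c/d\in(0,1/2),\qquad q(n)=\Big\lfloor\binom cd^{-1/d}n^\theta\Big\rfloor,\qquad\tau(n)=n+q(n).\]
The function $q$ has $O(N^\theta)$ jumps below $2N$. So $\tau^hn=n+hq(n)$ for all but $O_h(N^{2\theta})=o(N)$ values of $n\le N$. Expand $\alpha(n+hq(n))$ to order $d$ in $h$. The coefficient of $h^d$ tends to $1$ and the remainder is $O_h(q(n)/n)$, so we may take $p(h)=h^d$. \qed

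A \textbf{nilmanifold} is a compact quotient $Y=L/L_\Z$ of a connected, simply connected nilpotent Lie group by a lattice. Averages of continuous functions along polynomial orbits in $Y$ converge, and averages in two variables may be taken in either order~\cite{Lei}.

\begin{lem}\label{lem:equi}
Given $Y$, $F\in C(Y)$ and $\eps>0$, every sufficiently divisible modulus $W$ satisfies
\[\big|\Av_nF(b^{a(n)}y)-\Av_{r\le W}\Av_mF(b^{Wm+a(r)}y)\big|\le\eps\qquad\hbox{for all }b\in L,\ y\in Y.\]
\end{lem}

\pf For $a(n)=\lfloor n^c\rfloor$, Frantzikinakis~\cite{Fra09} proved that $\Av_nF(b^{a(n)}y)=\Av_mF(b^my)$. Now let $a$ be a polynomial. We claim that
\begin{equation}\label{eq:shift}
\Av_nF\big(g_j(a(n)+t_j)L_\Z\big)-\Av_nF\big(g_j(a(n))L_\Z\big)\to0
\end{equation}
whenever the maps $g_j:\Z\to L$ have $\log g_j$ polynomial of bounded degree, and each positive integer divides $t_j$ for all large $j$. It suffices to prove this along a subsequence. We use induction on $\dim L$, for all $a$ and $F$ at once.

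If both averages tend to $\int F$, we are done. Otherwise we use Green and Tao's Theorem 2.9 in~\cite{GT}, with the length of the orbit tending to infinity. It says that if the average of $F$ along a polynomial orbit $g$ of bounded degree differs from $\int F$ by more than $\delta$, then $\eta\circ g$ is constant modulo $1$ for some non-trivial homomorphism $\eta:L\to\R$ with $\eta(L_\Z)\subseteq\Z$. Here $\eta$ belongs to a finite set that does not depend on $g$.

So along a subsequence there is one $\eta$ for which $\eta(g_j(a(n)+t))$ is constant modulo $1$, where $t$ is $0$ or $t_j$. Comparing coefficients from the top down shows that the non-constant coefficients of $\eta\circ g_j$ are rational with bounded denominators. Rescale $\eta$ so that $\eta(L_\Z)=\Z$, and choose $\gamma\in L_\Z$ with $\eta(\gamma)=1$. For a suitable $q$ independent of $j$, and each $r$, we have
\[\eta(g_j(qm+r))=c_{j,r}+\phi_{j,r}(m)\]
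with $c_{j,r}\in[0,1)$ and $\phi_{j,r}$ an integer-valued polynomial. Then
\[g'_{j,r}(m):=\gamma^{-c_{j,r}}g_j(qm+r)\gamma^{-\phi_{j,r}(m)}\]
takes values in $\ker\eta$, has bounded degree, and satisfies $g_j(qm+r)L_\Z=\gamma^{c_{j,r}}g'_{j,r}(m)L_\Z$.

Split $n$ into classes $n_0$ modulo $q$, and write $a(qn+n_0)=qa'(n)+r$ with $r=a(n_0)$. Pass to a subsequence along which these finitely many $c_{j,r}$ converge, say to $c_r$. The inductive hypothesis for $\ker\eta$, applied to $a'$, $t_j/q$ and $F(\gamma^{c_r}\,\cdot)$, gives~\eqref{eq:shift}.

It follows that for sufficiently divisible $W$, the average $\Av_nF(b^{a(n)+Wm}y)$ is within $\eps$ of $\Av_nF(b^{a(n)}y)$ for all $b$, $y$ and $m$. Average over $m$ and exchange the two averages. The inner one then depends only on $n$ modulo $W$. \qed

\begin{lem}\label{lem:nil}
Let $f\in Z(v^{[t]})$ with $|f|\le1$, and let $\eps>0$. There are a function $f'$ with $|f'|\le1$ and $\|f-f'\|_1\le\eps$, a nilmanifold $Y=L/L_\Z$ of step at most $t$, a compact $\Theta\subset L$, and finitely many Lipschitz functions $F:Y\to[-1,1]$, with the following property. For all $x$ outside a set of measure $\eps$,
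\[\sup_m|f'(T^{mv}x)-F(b^my)|\le\eps\]
for one of these $F$ and some $b\in\Theta$, $y\in Y$.
\end{lem}

\pf The non-ergodic form of the Host-Kra structure theorem~\cite[Proposition 3.1]{CFH} provides $f'$ such that almost every sequence $(f'(T^{mv}x))_m$ is a uniform limit of basic nilsequences of step at most $t$. There are countably many nilmanifolds up to isomorphism. For each, take a countable dense set of Lipschitz functions and an exhaustion of the group by compact sets. The set of $x$ served by a given choice is measurable, by compactness. Finitely many choices therefore serve all but measure $\eps$, and we take the product of their nilmanifolds. \qed

\section{Sparse averages and partially insensitive functions}

Let $\G=\Z^k$, with basis $v_1,\dots,v_k$, and let $v_0=0$. Fix a non-principal ultrafilter, along which all limits in $\nu$ are taken. Given a $\G$-system, a sequence $a$ as above and integers $N_\nu\to\infty$, define
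\[\L(f_0,\dots,f_k):=\lim_\nu\Av_{n\le N_\nu}\int\prod_{i=0}^kT^{a(n)v_i}f_i.\]
The function $f_0$, and only $f_0$, may depend on $\nu$, subject to a uniform bound. Put
\[\bS_j(W):=\big(W(v_i-v_j)\big)_{0\le i\le k,\ i\ne j}.\]
The next result is the heart of the paper. It will be proved in Section~\ref{sec:control}.

\begin{thm}\label{thm:control}
If $\L(f_0,\dots,f_k)\ne0$, then for each $j\ge1$ there is a modulus $W$ such that $\|f_j\|_{\bS_j(W)}>0$.
\end{thm}

We will use three simple operations repeatedly.

\textbf{Duality.} For $j\ge1$ let $\D_j$ be the weak limit of $\Av_{n\le N_\nu}\prod_{i\ne j}T^{a(n)(v_i-v_j)}f_i$. In any extension, putting a function $f$ in position $j$ of $\L$ gives the value $\int f\D_j$.

\textbf{Transfer.} A function $b\in I(v_i-v_j)$ is \textbf{$\{i,j\}$-insensitive}. It satisfies $T^{a(n)v_i}b=T^{a(n)v_j}b$, so a factor $b$ may be moved from position $j$ to position $i$ without changing $\L$.

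\textbf{Rescaling.} Let $a$ be a polynomial and write $a(Wn+r)=Wa_r(n)+a(r)$. Then $\D_j$ is the mean over $r$ of the corresponding functions for the action $g\mapsto T^{Wg}$, the polynomial $a_r$, the lengths $N_\nu/W$, and translates of the $f_i$. So if $\|\D_j\|_{Wu_1,\dots,Wu_s,\bK}>0$, then for one of these rescaled averages $\|\D_j\|_{u_1,\dots,u_s,\bK}>0$. Hypotheses of the form $f_i\in Z(G^{[t]})$ pass to the rescaled average. Our conclusions about seminorms of the $f_i$ pass back from it, with every group multiplied by $W$. For fractional powers no rescaling is ever needed.

\begin{lem}\label{lem:remove}
Let the action of $\G$ extend to a larger abelian group, and let $\bH$ be a list of subgroups of that group. If $w\in Z(\bH)$ and $\L(f_0,\dots,wf_j,\dots,f_k)\ne0$, then $\L(f_0^\bH,\dots,f_k^\bH)\ne0$ on $X_\bH$.
\end{lem}

\pf The case $\bH=\emptyset$ is trivial. Otherwise, by approximation and linearity, assume that $w$ is a dual function. So are its translates. By (B3), the $n$th integral is at most $\|\prod_iT^{a(n)v_i}f_i\|_\bH$ in absolute value. The $2^{|\bH|}$th power of this is $\int\prod_iT^{a(n)v_i}f_i^\bH$. Now use Jensen's inequality. \qed

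Next we construct extensions that contain many insensitive functions. Let $\bu=(u_1,\dots,u_r)$ be part of a basis of $\G$, with coordinate functions $c_i$. On $X_\bu$, let $\rho_i$ apply $T^{u_i}$ to the coordinates with $\omega_i=1$, and write $\mathrm d(g)$ for the diagonal action of $g$. Now let $g\in\G$ act instead as $\mathrm d(g)-\sum_ic_i(g)\rho_i$, in additive notation. We obtain an action of
\[\G_1:=\G\oplus\Z\rho_1\oplus\dots\oplus\Z\rho_r,\qquad\hbox{in which}\quad\mathrm d(g)=g+\sum_ic_i(g)\rho_i.\]
On the coordinate $x_0$ this group acts through the projection $\pi:\G_1\to\G$, so $X_\bu$ is an extension of $X$. The element $u_i$ fixes the coordinates with $\omega_i=1$, and $\rho_i$ fixes the others. Therefore
\begin{equation}\label{eq:magic}
f^\bu=f\cdot b_1\cdots b_r\ \hbox{ with }b_i\in I(u_i),\qquad\hbox{and}\qquad f^\bu\in Z(u_i,\rho_i)\ \hbox{ for each }i.
\end{equation}

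Given $G\le\G$, call a subgroup of $\G$ \textbf{larger} if its rank exceeds that of $G$.

\begin{lem}[Splitting]\label{lem:split}
Let $\bu$ be as above, let $G$ be primitive, and suppose that $\|f\|_{\bu,\bA,G^{[s]}}>0$ with $s\ge1$. Then there are an abelian group $\tilde\G\ge\G$, a retraction $\pi:\tilde\G\to\G$, a $\tilde\G$-system $\tilde X$ having $X$ as a factor on which $\tilde\G$ acts through $\pi$, and a list $\tilde\bA$ of subgroups of $\tilde\G$, such that:
\begin{itemize}
\item $\pi\tilde\bA$ consists of $\bA$ together with some larger groups;
\item $\int f\,\chi\,w\,b_1\cdots b_r\ne0$ for some $t\ge1$, $\chi\in Z(G^{[t]})$, $w\in Z(\tilde\bA)$ and $b_i\in I(u_i)$.
\end{itemize}
\end{lem}

\pf Let $F=f^\bu$, so that $\|F\|_{\mathrm d\bA,(\mathrm dG)^{[s]}}>0$. By~\eqref{eq:magic} and Lemma~\ref{lem:concat}(i), applied for $i=1,\dots,r$ in turn, we may replace each copy of $\mathrm dG$ by the $2^r$ groups
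\[\mathrm dG+\Z\eta_1+\dots+\Z\eta_r,\qquad\eta_i\in\{u_i,\rho_i\}.\]
Consider one of them. If $\eta_i=u_i\notin G$ for some $i$, then its image under $\pi$ is larger, because $G$ is primitive. Otherwise it contains every $\rho_i$: either $\eta_i=\rho_i$, or $\eta_i=u_i\in G$ and $\rho_i=\mathrm d(u_i)-u_i$. In that case it contains $G$, and we shrink it to $G$. Thus $\|F\|_{\bA_1,G^{[t]}}>0$, where $t\ge1$ and $\pi\bA_1$ consists of $\bA$ and larger groups.

Let $\tilde X=(X_\bu)_{\bA_1}$, with $\G_1$ acting diagonally, regarded as an extension through its coordinate $0$. For the $i$th member of $\bA_1$, adjoin a new copy of that group acting only on the coordinates with $\omega_i=0$. These copies form $\tilde\bA$, and $\pi$ is defined on each as on the original group. Then $F^{\bA_1}=F\cdot w$, where $w$ is a product of functions each invariant under some member of $\tilde\bA$. Hence $w\in Z(\tilde\bA)$. Finally, $\chi:=\sfE(F^{\bA_1}\,|\,Z(G^{[t]}))$ is non-zero, so $\int Fw\chi\ne0$. Substitute~\eqref{eq:magic}. \qed

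\section{The structure of averages along a subgroup}

We now study $\L$ when the functions lie in $Z(G^{[t]})$. Positions that agree modulo $G$ will then merge into a single position carrying a nilsequence. The first lemma deals with such merged positions.

\begin{lem}\label{lem:PET}
Let $\G'\le\G$, and let $\mathcal P$ be a shift-invariant group of polynomial maps $\Z\to\G'$ that contains the constants. Suppose that a probability space carries an action $S$ of $\mathcal P$ and an automorphism $\s$ with $\s S^P=S^{P(\cdot+1)}\s$. Let $\F\subset\mathcal P$ be a finite set containing $0$, no two members of which differ by a constant. If $V_P\in Z(\s^{[t]})$ for $P\in\F$ and
\[\int\prod_{P\in\F}S^PV_P\ne0,\]
then $\|V_0\|_\bC>0$ for some list $\bC$ of non-trivial cyclic subgroups of $\G'$.
\end{lem}

\pf Constants commute with $\s$ and so preserve $Z(\s^{[t]})$. We may therefore normalize each $P$ to vanish at $0$. Put $\s_P=S^P\s S^{-P}$, so that $S^PV_P\in Z(\s_P^{[t]})$. If $\F=\{0\}$, take $\bC=\emptyset$. Otherwise let $D$ be the largest degree in $\F$.

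Suppose that $D=1$. If $P(n)=nc_P$ then $\s_P=S^{-c_P}\s$, so all these maps lie in the abelian group generated by $\s$ and $\G'$. The product of the $S^PV_P$ over $P\ne0$ lies in $Z(\bH)$, where $\bH$ lists each such $\s_P$ exactly $t$ times. Hence $\|V_0\|_\bH>0$. Since $V_0\in Z(\s^{[t]})$, Lemma~\ref{lem:concat}(i) lets us replace each entry $\s_P$ by copies of $\langle\s,\s_P\rangle$. We then shrink these to $\langle c_P\rangle$.

Suppose that $D\ge2$, and choose $Q\in\F$ of degree $D$. Let $w_j$ be the number of distinct leading coefficients among the polynomials $P-Q$ of degree $j$. We argue by lexicographic induction on $(D,w_D,\dots,w_1)$.

The product $U=\prod_{P\ne Q}S^PV_P$ correlates with a member of $Z(\s_Q^{[t]})$, so its seminorm along $\s_Q^{[t]}$ is positive. Therefore
\[\int\prod_{\omega\in\{0,1\}^t}\s_Q^{\omega\cdot h}U\ne0\]
for a set of $h\in\Z^t$ of positive density. Here
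\[\s_Q^mS^PV_P=S^{P^m}\s^mV_P,\qquad P^m:=Q+(P-Q)(\cdot+m).\]
If $P\ne0$, then $P^m$ is constant for only finitely many $m$, since this is a polynomial condition that fails at $m=0$. If $P=0$, then $P^m$ is constant only for $m=0$, since $D\ge2$. We may thus choose $h$ so that $P^{\omega\cdot h}$ is constant only when $P=0$ and $\omega=0$. After normalizing and collecting terms, we have a non-zero integral of the original form, for a new family $\F'\ne\{0\}$ and the same $V_0$.

If $\F'$ has maximal degree less than $D$, induction applies. Otherwise choose $Q'\in\F'$ of degree $D$ for which $j:=\deg(Q'-Q)$ is least. The differences $P'-Q$ with $P'\in\F'$ have the same leading terms as the non-zero $P-Q$. None has degree below $j$, since such a $P'$ would itself have degree $D$. So passing from $(\F,Q)$ to $(\F',Q')$ preserves $w_i$ for $i>j$ and lowers $w_j$ by one. \qed

\begin{prop}\label{prop:all}
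Let $G$ be primitive, let $f_1,\dots,f_k\in Z(G^{[t]})$, and suppose that $\L(f_0,\dots,f_k)\ne0$. Then $\|f_k\|_{\bS_k(W),\bB}>0$ for some modulus $W$ and some list $\bB$ of larger subgroups of $\G$.
\end{prop}

\pf Assume that all $|f_i|\le1$. Write $\G=G\oplus\G'$ and, correspondingly, $v_i=g_i+u_i$. Then $g_0=0$, and $f_i\in Z(g_i^{[t]})$ for $i\ge1$. For $u\in\{u_0,\dots,u_k\}$ put
\[V_u(x,n):=\prod_{i:\,u_i=u}f_i(T^{a(n)g_i}x).\]

\emph{Step 1: an auxiliary system.} Let $S^y(x,s)=(T^{\lfloor s+y\rfloor}x,\{s+y\})$, $y\in\R^k$, be the suspension flow on $X\times[0,1)^k$. Consider uniformly bounded families $U(z,n)$ of functions on this space, which may also depend on $\nu$. Their mean is
\[\sfm(U):=\lim_\nu\Av_{n\le N_\nu}\int U(z,n)\,dz,\]
and we identify $U$ with $U'$ if $\sfm(|U-U'|)=0$.

With $\tau$, $p$ and $d$ from Lemma~\ref{lem:tau}, and for any sequence $y(n)\in\R^k$, define
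\[\s U(z,n):=U(z,\tau n),\qquad S^yU(z,n):=U(S^{y(n)}z,n).\]
The image of $\tau$ has density one, so these operators are invertible and preserve $\sfm$. They satisfy $\s S^y=S^{y\circ\tau}\s$. We restrict attention to those $U$ with $S^yU=U$ whenever $y(n)\to0$ in density. These form an invariant algebra, which contains every family that does not depend on $s$.

Let $\mathcal P$ consist of the polynomials $P=\sum_jp(\cdot+j)e_j+e$ with $e_j,e\in\G'$, and let $P$ act as $S^y$ with $y(n)=\sum_j\alpha(\tau^jn)e_j+e$. This is well defined. Indeed, if $P=0$, then differentiation shows that $\sum_jR(j)e_j=0$ for every $R$ of degree less than $d$, and so $y(n)\to0$ in density by Lemma~\ref{lem:tau}. The invariant algebra generated by the $V_u$ and the families $V'_u$ below is separable. It is therefore represented by a probability space with an action as in Lemma~\ref{lem:PET}.

Set $V'_u:=S^{-\{\alpha\}(u-u_k)}V_u$, so that $V'_{u_k}=V_{u_k}$. Since $\alpha-\{\alpha\}=a$,
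\begin{equation}\label{eq:blocks}
\L(f_0,\dots,f_k)=\sfm\Big(\prod_uS^{\alpha(u-u_k)}V'_u\Big).
\end{equation}

\emph{Step 2: each $V'_u$ lies in $Z(\s^{[dt+1]})$.} We have
\[V'_u(x,s,n)=\sum_eV_u(T^ex,n)\,1\big[\lfloor s-\{\alpha(n)\}(u-u_k)\rfloor=e\big],\]
where $e$ ranges over a fixed finite set. Fix $\eps>0$. By Lemma~\ref{lem:nil}, at a mean cost of $O(\eps)$ we may replace each factor $f_i(T^{a(n)g_i+e}x)$ with $i\ge1$ by an expression
\[F(b^{a(n)}y)=F(b^{-\{\alpha(n)\}}b^{\alpha(n)}y),\qquad b\in\Theta.\]
A factor coming from $f_0$ does not depend on $n$.

If $\alpha$ is a polynomial, the fractional parts vanish. Otherwise $\alpha(n)$ is equidistributed modulo $1$, and for each $s$ the dependence on $\{\alpha(n)\}$ has boundedly many jumps. Lipschitz cutoffs remove these at a further mean cost of $O(\eps)$.

Now fix $H$ and apply Lemma~\ref{lem:tau}. Up to a mean error $O(\eps)$, the windows
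\[h\mapsto V'_u(x,s,\tau^hn),\qquad1\le h\le H,\]
are polynomial nilsequences of degree at most $dt$. Their nilmanifold and Lipschitz bound depend on $\eps$, but not on $H$.

Let $U$ belong to our algebra, with $|U|\le1$ and $|\sfm(UV'_u)|\ge\delta$, and take $\eps$ much smaller than $\delta$. By $\s$-invariance, a proportion $\gg\delta$ of the windows of $U$ have correlation $\gg\delta$ with such nilsequences. Any bounded sequence with such a correlation has Gowers $U^{dt+1}[H]$ norm bounded below independently of $H$~\cite[Appendix G]{GTZ}. Average over windows and let $H\to\infty$. By (B1), the seminorm of $U$ along $\s^{[dt+1]}$ is bounded below by a positive quantity that does not depend on $U$. By approximation, $V'_u$ is orthogonal to every function on which this seminorm vanishes, as required.

\emph{Step 3: separating the merged positions.} Apply Lemma~\ref{lem:PET} to~\eqref{eq:blocks}. It gives a list $\bC$ of non-trivial cyclic subgroups of $\G'$ with $\|V_{u_k}\|_\bC>0$. Writing $B=\{i:u_i=u_k\}$, this says that
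\[\kappa:=|\Av_h\,J(h)|>0,\qquad J(h):=\lim_\nu\Av_{n\le N_\nu}\int\prod_{i\in B}T^{a(n)g_i}\Delta_hf_i,\]
where $h$ ranges over the product of the groups in $\bC$.

\emph{Step 4: comparison with linear averages.} Apply Lemma~\ref{lem:nil} with a small $\eps$ to each $f_i$, $i\in B\setminus\{0\}$. For every $h$, the sequence
\[m\mapsto\prod_{i\in B\setminus\{0\}}\Delta_hf_i(T^{mg_i}x)\]
is then approximated by sequences $F(b^my)$. They live on one product nilmanifold, and $F$ comes from one finite set. Neither of these, nor the $O(\eps)$ bound on the mean error, depends on $h$. So Lemma~\ref{lem:equi} supplies a single modulus $W$ that works for every $h$.

By dominated convergence, the average of this sequence over $m=a(n)$, $n\le N$, is within $O(\eps)$ in $L^1(\mu)$ of its average over $m=Wm'+a(r)$, $m'\le M$, $r\le W$, once $N$ and $M$ are large. If $0\in B$, multiply by the bounded function $\Delta_hf_0$. Now integrate, let $M\to\infty$ and use (B4), noting that $g_i-g_k=v_i-v_k$ for $i\in B$. For small enough $\eps$ we obtain
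\[|J(h)|\le\kappa/2+\|\Delta_hf_k\|_{\bS_k(W)}\qquad\hbox{for all }h.\]
Averaging over $h$ and using Jensen's inequality gives $\|f_k\|_{\bS_k(W),\bC}>0$. Finally, $f_k\in Z(G^{[t]})$, so Lemma~\ref{lem:concat}(i) replaces each $C\in\bC$ by copies of the larger group $C+G$. \qed

\begin{prop}\label{prop:one}
Assume Theorem~\ref{thm:control} for all smaller values of $k$. Then Proposition~\ref{prop:all} remains true when only $f_k$ is assumed to lie in $Z(G^{[t]})$.
\end{prop}

\pf We show by induction on $j=0,\dots,k-1$ that it is enough to assume $f_{j+1},\dots,f_k\in Z(G^{[t]})$ for some $t$. The case $j=0$ is Proposition~\ref{prop:all}, so let $j\ge1$.

Since $\D_j\ne0$, the value of $\L$ remains non-zero when $f_j$ is replaced by $\D_j$. Apply Lemma~\ref{lem:remove} to eliminate the functions in positions $k,k-1,\dots,j+1$ one after another. What remains is a non-zero average on $X_{G^{[s]}}$, $s=(k-j)t$, that involves only the positions $0,\dots,j$. Theorem~\ref{thm:control} applies to it, and gives
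\[\|\D_j\|_{W(v_0-v_j),\dots,W(v_{j-1}-v_j),G^{[s]}}>0\]
for some modulus $W$. After rescaling we may assume that $W=1$.

Apply Lemma~\ref{lem:split} with $\bA=\emptyset$, and transfer the insensitive factors. This yields
\[\L(f_0b_0,\dots,f_{j-1}b_{j-1},\chi w,f_{j+1},\dots,f_k)\ne0,\]
where $\chi\in Z(G^{[t']})$, $w\in Z(\tilde\bA)$, and every member of $\pi\tilde\bA$ is larger. Remove $w$ by Lemma~\ref{lem:remove}. On $\tilde X_{\tilde\bA}$ we obtain a non-zero average whose functions in positions $j,\dots,k$ all lie in $Z(G^{[\max(t,t')]})$. The inductive hypothesis gives $\|f_k^{\tilde\bA}\|_{\bS_k(W'),\bB}>0$ for some $W'$ and some list $\bB$ of larger groups. Since $f_k$ is lifted from $X$, this says that $\|f_k\|_{\bS_k(W'),\bB,\pi\tilde\bA}>0$. \qed

\section{Seminorm control for sparse averages}\label{sec:control}

\textbf{Proof of Theorem~\ref{thm:control}}\quad We use induction on $k$. The averages of $e^{2\pi i\theta a(n)}$ tend to zero unless $W\theta\in\Z$ for some modulus $W$. By the spectral theorem, this settles the case $k=1$.

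Let $k\ge2$. By symmetry we may take $j=1$. We prove the following claim for every list $\bK$ of primitive subgroups of $\G$, for all systems and averages simultaneously:
\[\|\D_k\|_{\bS_k(1),\bK}>0\quad\Longrightarrow\quad\|f_1\|_{\bS_1(W)}>0\ \hbox{ for some modulus }W.\]
This suffices: if $\L\ne0$ then $\D_k\ne0$, and the hypothesis holds when $\bK$ consists of the trivial group.

Let $n_r$ be the number of members of $\bK$ of rank $r$, counted with multiplicity. We argue by lexicographic induction on $(n_0,n_1,\dots,n_k)$.

Suppose first that $\bK$ is empty. By~\eqref{eq:magic}, in some extension $\D_k$ correlates with a product $b_0\cdots b_{k-1}$ in which $b_i$ is $\{i,k\}$-insensitive. After transfer,
\[\L(f_0b_0,\dots,f_{k-1}b_{k-1},1)\ne0.\]
The theorem for $k-1$ gives $\int f_1^\bL b_1^\bL\ne0$, where $\bL=(W(v_i-v_1))_{i\ne1,k}$ for some modulus $W$. As $b_1^\bL$ is invariant under $v_k-v_1$, it follows that $\|f_1\|_{\bL,v_k-v_1}>0$. This proves the claim in this case.

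Now let $\bK=(\bA,G)$. Lemma~\ref{lem:split}, with $\bu=\bS_k(1)$, gives
\begin{equation}\label{eq:corr}
\int\D_k\,\chi\,w\,b_0\cdots b_{k-1}\ne0,
\end{equation}
where $\chi\in Z(G^{[t]})$, $w\in Z(\tilde\bA)$ and $b_i$ is $\{i,k\}$-insensitive. In $\tilde X$, let $\Psi$ be the join of the factors
\[Z(\tilde\bA,\bS_k(W),\bB)\]
over all moduli $W$ and all lists $\bB$ of larger subgroups of $\G$. These form a countable directed family, and $w$ and all the $b_i$ lie in $\Psi$.

Put $\chi':=\chi-\sfE(\chi\,|\,\Psi)$. By Lemma~\ref{lem:commute}, $\chi'$ still lies in $Z(G^{[t]})$. Suppose that~\eqref{eq:corr} held with $\chi'$ in place of $\chi$. Then
\[\L(f_0b_0,\dots,f_{k-1}b_{k-1},\chi'w)\ne0.\]
Lemma~\ref{lem:remove}, followed by Proposition~\ref{prop:one} on $\tilde X_{\tilde\bA}$, would give $\|\chi'\|_{\tilde\bA,\bS_k(W),\bB}>0$ for some $W$ and $\bB$. This is impossible, because $\sfE(\chi'\,|\,\Psi)=0$.

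So~\eqref{eq:corr} holds with $\sfE(\chi\,|\,\Psi)$ in place of $\chi$, and hence $\sfE(\D_k\,|\,\Psi)\ne0$. By directedness, and since $\D_k$ is lifted from $X$,
\[\|\D_k\|_{\bS_k(W),\pi\tilde\bA,\bB}>0\]
for some $W$ and $\bB$. The list $(\pi\tilde\bA,\bB)$ consists of $\bA$ and some larger groups. We make the latter primitive by Lemma~\ref{lem:concat}(ii), and we rescale so that $W=1$. One copy of $G$ has now been replaced by groups of higher rank, so the inductive hypothesis completes the proof. \qed

\section{The main theorems for sated systems}

It remains to turn the seminorms of Theorem~\ref{thm:control} into insensitive functions. In any $\Z^k$-system let
\[\Phi_W:=\bigvee_{i=0}^{k-1}I\big(W(v_i-v_k)\big).\]

\begin{dfn}[Sated systems]
A system $X$ is \textbf{sated} if, for every $W\ge1$ and every function $f$ on $X$, the conditional expectation $\sfE(f\,|\,\Phi_W)$ is unchanged by passing to any extension.
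\end{dfn}

We use two results of Austin. First, every system has a sated extension. This is the energy increment argument of~\cite{Aus11}, in the general form of~\cite[Corollary 3.6]{Aus16}. Second, given an extension of the restriction of a system to a subgroup, there is an extension of the whole system whose restriction factors through it~\cite[Theorem 2.1]{Aus16}.

\begin{lem}\label{lem:sated}
If $X$ is sated and $\|f\|_{\bS_k(W)}>0$, then $\sfE(f\,|\,\Phi_W)\ne0$.
\end{lem}

\pf The list $\bS_k(W)$ is a basis of $W\G$. By~\eqref{eq:magic}, the restriction of $X$ to $W\G$ has an extension in which $f$ correlates with a member of $\Phi_W$. By the second result above, this also happens in an extension of the $\G$-system. Satedness gives the conclusion. \qed

\textbf{Proof of Theorem~\ref{thm:limit}}\quad We use induction on $k$, the case $k=0$ being trivial. Write $T^{v_i}=T_i$ and assume that $|f_i|\le1$. Passing to an extension changes none of the norms in question, so assume that the system is sated.

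Consider (ii), and let $\Phi=\bigvee_W\Phi_W$. If $\sfE(f_k\,|\,\Phi)=0$, then all the seminorms $\|f_k\|_{\bS_k(W)}$ vanish by Lemma~\ref{lem:sated}. Theorem~\ref{thm:control}, applied with $f_0=A_{N_\nu}(p)$ for arbitrary $N_\nu\to\infty$, then shows that $\|A_N(p)\|_2\to0$ for every non-constant $p$.

We may therefore replace $f_k$ by $\sfE(f_k\,|\,\Phi)$. At a cost of $\eps/4$ in each average, we may further replace it by a finite sum of products $b_0\cdots b_{k-1}$ with $b_i\in I(W_0(v_i-v_k))$, for a single $W_0$. If $p(n)\equiv r\pmod{W_0}$ for all $n$, then
\[T^{p(n)v_k}b_i=T^{p(n)v_i}b_{i,r},\qquad b_{i,r}:=T^{r(v_k-v_i)}b_i.\]
So the contribution of one product is $b_{0,r}$ times an average for $T_1,\dots,T_{k-1}$ and the functions $f_ib_{i,r}$. There are finitely many products and finitely many residues $r$. Apply the inductive hypothesis to each with a small enough error, and let $W$ be a common multiple of $W_0$ and the resulting moduli.

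For (i), argue in the same way with $\Phi=\Phi_1$, $W_0=1$ and $\eps$ arbitrary. Theorem~\ref{thm:control} controls $A_N(\lfloor n^c\rfloor)$, and (B4) controls $A_N(n)$. \qed

\textbf{Proof of Theorem~\ref{thm:comb}}\quad By Furstenberg's correspondence principle, it suffices to show that
\begin{equation}\label{eq:rec}
\liminf_N\Av_{n\le N}\,\mu\Big(A\cap\bigcap_{i=1}^kT_i^{-a(n)}A\Big)>0
\end{equation}
whenever $T_1,\dots,T_k$ commute and $\mu(A)>0$. For $a(n)=n$ this is the theorem of Furstenberg and Katznelson, which Austin~\cite{Aus10} derives from the infinitary removal lemma. In that case the left side is at least some $\kappa>0$ depending only on $k$ and $\mu(A)$~\cite{BHMP}.

For $a(n)=\lfloor n^c\rfloor$, inequality~\eqref{eq:rec} now follows from Theorem~\ref{thm:limit}(i).

Let $a$ be an intersective polynomial. Take $W$ from Theorem~\ref{thm:limit}(ii) with $f_i=1_A$ and $\eps=\kappa/2$, and choose $r$ with $W\mid a(r)$. The polynomials $a(Wn+r)$ and $Wn$ both take all their values in $W\Z$. The average along $Wn$ is at least $\kappa$ in the limit, by the linear case for $T_1^W,\dots,T_k^W$. So the average along $a(Wn+r)$ has lower limit at least $\kappa/2$. All terms in~\eqref{eq:rec} are non-negative, so its left side is at least $\kappa/(2W)$. \qed

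\parskip 0pt
\end{document}
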